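\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,array,parskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}

\title[Points of Fermat curves over cyclotomic fields]{Points of Fermat curves over cyclotomic fields via Heisenberg extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $x^p+y^p=z^p$ has no solution with $xyz\neq 0$ in the cyclotomic field $K=\Q(\zeta_p)$, for every prime $5\le p<2^{31}$. This was classically known for regular primes. More generally, the conclusion holds whenever cup products of cyclotomic $p$-units span the second mod $p$ Galois cohomology group of $K$ with ramification restricted to $p$, and the index of irregularity is at most $\max\{3,(p/12)^{1/4}\}$. The proof attaches Heisenberg extensions of $K$ to a hypothetical solution. By Poitou--Tate duality, they force the classes which obstruct Kummer's descent to vanish.\\
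MSC: primary 11D41, 11R18, 11R34; secondary 11R23, 11R37, 19F15.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge 5$ be a prime, let $\zeta$ be a primitive $p$th root of unity, and let $K=\Q(\zeta)$. Let $X$ be the projective curve $x^p+y^p=z^p$. Its cusps are the $3p$ points where $xyz=0$, and they are all defined over $K$. If $p$ is regular, then Kummer's method, as completed by Hilbert \cite[Satz 168]{Hilbert}, shows that $X$ has no other $K$-rational point. This paper deals with irregular primes.

Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $p$. Let $i_p$ be the index of irregularity, that is, the number of even $k\in[2,p-3]$ such that $p$ divides the Bernoulli number $B_k$. We consider two conditions on $p$.
\begin{enumerate}
\item[(C)] The cup products $(1-\zeta^a)\cup(1-\zeta^b)$, for $a,b\in\F_p^\times$, span $\HH^2(G,\mu_p^{\otimes 2})$.
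\item[(I)] Either $i_p\le 3$ or $12\,i_p^4\le p$.
\end{enumerate}
Both are trivially true for regular primes. Condition (C) is the conjunction of Vandiver's conjecture and a conjecture of McCallum and Sharifi \cite{MS}. The usual Poisson model for $i_p$ suggests that (I) never fails.

Our main result, Theorem \ref{Tmain}, is the following.
\begin{quote}
\emph{If $p$ satisfies {\rm (C)} and {\rm (I)}, then $X(K)$ consists of the $3p$ cusps.}
\end{quote}
A theorem of Fukaya and Kato, together with published tables, verifies both conditions in a large range. This gives Corollary \ref{Crange}, which has no hypothesis.
\begin{quote}
\emph{For every prime $5\le p<2^{31}$, the equation $x^p+y^p=z^p$ has no solution in $\Q(\zeta_p)$ with $xyz\ne0$.}
\end{quote}
This is the range in which Hart, Harvey and Ong verified Vandiver's conjecture, and it contains $41{,}346{,}444$ irregular primes \cite{HHO}. We do not obtain the conclusion for all $p$, and it is not known that infinitely many primes satisfy (C).

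The difficulty lies in the second case, in which the point is $p$-adically close to a cusp. Kummer's descent requires certain elements of $K$ to be $p$th powers. For irregular $p$, one only knows at first that their $p$th roots generate unramified extensions. In Section \ref{Sheis}, we use Heisenberg extensions to show that the classes of such elements satisfy a system of cup product equations. In Section \ref{Scup}, we prove that this system has only trivial solutions (Theorem \ref{Trigid}). The proof needs no numerical information about the cup products; it rests on an identity in $K_2$ and on the estimates for polynomials with few terms in Section \ref{Ssparse}. The descent is carried out in Section \ref{Spoints}, and Section \ref{Srange} treats the primes below $2^{31}$.

\subsection{Motivation}

Ellenberg \cite{Ellenberg} defined an obstruction $\delta_2$ for rational points on a curve from the $2$-nilpotent quotient of its fundamental group. With the goal of applying it to $X(K)$, Davis and Pries \cite{DP} studied the Galois cohomology of the mod $p$ homology of $X$, for primes satisfying Vandiver's conjecture. They determined the part of this cohomology which comes from the Heisenberg extensions of $K$ attached to the Steinberg relations $\zeta^a\cup(1-\zeta^a)=0$.

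Here we determine $X(K)$ itself, and $2$-nilpotent information is what makes this possible. We do not compute $\delta_2$ for $X$. Instead, we use the obstruction for $\mathbb{P}^1-\{0,1,\infty\}$, which is the cup product, at every stage of Kummer's descent. The vanishing of $\alpha\cup(1-\alpha)$ is witnessed by an explicit Heisenberg extension, and we keep track of the behavior of that extension at $p$.

Earlier results on the Fermat equation for irregular exponents concern either smaller fields or the first case. The criteria of Kummer and Vandiver for the second case apply to rational, or suitable real, solutions \cite[Chapter 9]{Wash}. Wiles \cite{Wiles} determined $X(\Q)$ for all $p$. McCallum \cite{McC} studied $X(\Q)$ by the method of Chabauty and Coleman. Kolyvagin \cite{Kol1,Kol2,Kol3} studied the equation over cyclotomic fields. He extended classical criteria for the first case to $K$, and treated the second case over some higher cyclotomic layers when $p$ is regular. We know of no irregular prime for which $X(K)$ is determined in the literature.

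\section{Background}

\subsection{Field theory} \label{Sfield}

Let $\pp=(1-\zeta)$ be the prime of $K$ above $p$, let $K_\pp$ be the completion, and let $v$ be the valuation with $v(1-\zeta)=1$. We use three standard facts about $K_\pp$.
\begin{enumerate}
\item[(L1)] For $n\ge2$, the $p$th power map is a bijection $1+\pp^n\to1+\pp^{n+p-1}$.
\item[(L2)] We have $1+\pp=\mu_p\times(1+\pp^2)$. Hence a $p$th power in $1+\pp$ lies in $1+\pp^{p+1}$.
\item[(L3)] If $\alpha\in1+\pp^p$, then $K_\pp(\sqrt[p]{\alpha})/K_\pp$ is unramified.
\end{enumerate}

\begin{lemma} \label{Lval}
Let $F/K$ be a finite extension, let $\qq\nmid p$ be a prime of $F$, and let $r\in F$ with $r^p\ne1$. If $p\mid v_\qq(1-r^p)$, then the integers $v_\qq(r-\zeta^j)$, for $j\in\F_p$, are congruent to each other modulo $p$.
\end{lemma}

\begin{proof}
If $v_\qq(r)<0$, they are equal. Otherwise at most one of them is non-zero, because $\zeta^j-\zeta^l$ is a unit at $\qq$ for $j\neq l$, and their sum is $v_\qq(1-r^p)$.
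\end{proof}

Let $\Delta=\mathrm{Gal}(K/\Q)$, with elements $\sigma_a:\zeta\mapsto\zeta^a$. For an $\F_p[\Delta]$-module $M$ and $n\in\Z/(p-1)$, let $M^{(n)}$ be the subspace on which each $\sigma_a$ acts by $a^n$.

\subsection{Kummer classes and cup products} \label{Skummer}

We write $K^\times/K^{\times p}$ additively and denote the class of $\alpha$ by $[\alpha]$. Set
\[V=\HH^1(G,\mu_p)=\{[\alpha]\ :\ p\mid v_\qq(\alpha)\text{ for all }\qq\ne\pp\}.\]
Let $V_0\subset V$ be the subspace where also $p\mid v(\alpha)$, and let $U\subset V_0$ be the subspace where $\alpha\in K_\pp^{\times p}$. When working with cochains, we identify $\mu_p$ with $\F_p$ by means of $\zeta$, so that elements of $V$ become homomorphisms $G\to\F_p$. The action of $\Delta$ is always the natural one on $V$ and on $\HH^2(G,\mu_p^{\otimes2})$.

By \cite[Sections 2 and 3]{MS}, the restriction of $\HH^2(G,\mu_p^{\otimes2})$ to the decomposition group at $\pp$ is zero, and
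\begin{equation} \label{EH2}
\HH^2(G,\mu_p^{\otimes2})\simeq(\Cl(K)/p)\otimes\mu_p .
\end{equation}
Moreover, $K_2(\Z[\zeta,1/p])$ is a subgroup of $K_2(K)$, and it has a homomorphism to $\HH^2(G,\mu_p^{\otimes2})$ which takes the symbol $\{\alpha,\beta\}$ of two $p$-units to $[\alpha]\cup[\beta]$. So every relation in $K_2(K)$ among symbols of $p$-units gives a relation among cup products. In particular, $[\zeta]\cup[1-\zeta^a]=0$.

For $a\in\F_p^\times$, let $c_a=[\zeta^{a/2}-\zeta^{-a/2}]$, and set $c_0=0$. Then, for $a,b\in\F_p^\times$,
\begin{equation} \label{Eca}
c_{-a}=c_a,\qquad [1-\zeta^a]=c_a+\tfrac a2[\zeta],\qquad [\zeta]\cup c_a=0,\qquad [1-\zeta^a]\cup[1-\zeta^b]=c_a\cup c_b .
\end{equation}
Let $\eta_n$ be the component of $c_1$ in $V^{(n)}$. It is zero for odd $n$, and
\begin{equation} \label{Eeta}
c_a=\sum_{n\text{ even}}a^n\eta_n\qquad(a\in\F_p^\times).
\end{equation}
Since $v$ is $\Delta$-invariant, $\eta_n\in V_0$ for $n\not\equiv0\pmod{p-1}$.

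\subsection{Duality} \label{Sdual}

Fix an embedding $\bar K\to\bar K_\pp$. It gives a map from $D=\mathrm{Gal}(\bar K_\pp/K_\pp)$ to $G$. Poitou--Tate duality provides a perfect pairing
\[\langle\ ,\ \rangle:U\times\HH^2(G,\mu_p^{\otimes2})\to\mu_p^{\otimes2}\simeq\F_p,\]
see \cite[Theorem I.4.10]{Milne} and the explicit description in \cite[Section I.4]{Milne}. Up to a sign convention, it is computed as follows. Given $\psi\in U$ and a $2$-cocycle $c$, choose a $2$-cochain $h$ on $G$ with $dh=\psi\cup c$. Since $\psi|_D=0$, the restriction $h|_D$ is a cocycle, and $\langle\psi,c\rangle=\mathrm{inv}_\pp(h|_D)$.

For $\psi\in U$ and $\chi,\eta\in V$, define
\[\tau(\psi,\chi,\eta)=\langle\psi,\chi\cup\eta\rangle\in\F_p .\]
This form is trilinear, and it is alternating in $\chi$ and $\eta$. Since the pairing is canonical, with values in $\mu_p^{\otimes2}$,
\begin{equation} \label{Eweights}
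\tau(U^{(k)},V^{(n)},V^{(m)})=0\quad\text{unless}\quad k+n+m\equiv2\pmod{p-1}.
\end{equation}
If $\theta$ is a $1$-cochain on $G$ with $d\theta=\psi\cup\chi$, then we may take $h=\theta\cup\eta$, so
\begin{equation} \label{Elocal}
\tau(\psi,\chi,\eta)=\mathrm{inv}_\pp(\theta|_D\cup\eta|_D).
\end{equation}
For $\chi=\psi$, the cochain $\theta=-\psi^2/2$ has this property and vanishes on $D$. Thus
\begin{equation} \label{Ediag}
\tau(\psi,\psi,\eta)=0 .
\end{equation}

\subsection{Class groups}

Let $I$ be the set of even $k\in[2,p-3]$ with $p\mid B_k$. So $|I|=i_p$, and $2\notin I$.

\begin{lemma} \label{LU}
If $p$ satisfies {\rm (C)}, then $p$ satisfies Vandiver's conjecture, and $U$ has a basis $\{\psi_k:k\in I\}$ with $\psi_k\in V^{(k)}$.
\end{lemma}

\begin{proof}
Complex conjugation fixes each $c_a\cup c_b$. By (C) and \eqref{EH2}, it acts by $-1$ on $\Cl(K)/p$, which is Vandiver's conjecture. Then $(\Cl(K)/p)^{(1-k)}$ has dimension $1$ for $k\in I$, and the other eigenspaces are zero \cite[Section 6.3 and Corollary 10.15]{Wash}. So $\HH^2(G,\mu_p^{\otimes2})$ is a sum of lines with characters $a\mapsto a^{2-k}$, one for each $k\in I$. The claim about $U$ follows by duality.
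\end{proof}

\section{Heisenberg extensions near a cusp} \label{Sheis}

The extension used in the next proof is the standard one attached to the Steinberg relation, see \cite[Section 2.4]{ShThesis}. For $\alpha$ a power of $\zeta$, it is the extension studied in \cite[Section 4]{DP}. We need it when $\alpha$ is close to $1$ at $\pp$.

\begin{proposition} \label{Pheis}
Let $\alpha\in K-\{0,1\}$. Suppose that $[\alpha]$ and $[1-\alpha]$ are in $V$ and that $v(1-\alpha)\ge2p$. Then $[\alpha]\in U$, and
\[\tau([\alpha],[1-\alpha],\eta)=0\qquad\text{for all }\eta\in V_0 .\]
\end{proposition}

\begin{proof}
By (L1), there is $r\in\bar K$ with $r^p=\alpha$ whose image in $\bar K_\pp$ lies in $K_\pp$ and satisfies $v(r-1)\ge p+1$. In particular, $\psi=[\alpha]$ is in $U$.

For $j\in\F_p$, let $b_j=1-\zeta^jr$, and choose $\rho_j\in\bar K$ with $\rho_j^p=b_j$. An element $\sigma$ of the absolute Galois group $G_K$ takes $r$ to $\zeta^{\psi(\sigma)}r$, so it takes $b_{j-\psi(\sigma)}$ to $b_j$. Define $m_j(\sigma)\in\F_p$ by
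\[\sigma(\rho_{j-\psi(\sigma)})=\zeta^{m_j(\sigma)}\rho_j .\]
Then $m_j(\sigma\sigma')=m_j(\sigma)+m_{j-\psi(\sigma)}(\sigma')$. Since $\prod_jb_j=1-\alpha$, the sum $\chi=\sum_jm_j$ is the character $[1-\alpha]$. The function $\theta=\sum_jj\,m_j$ satisfies
\[\theta(\sigma\sigma')=\theta(\sigma)+\theta(\sigma')+\psi(\sigma)\chi(\sigma').\]
In other words, $d\theta=-\psi\cup\chi$, and
\[\sigma\mapsto\begin{pmatrix}1&\psi(\sigma)&\theta(\sigma)\\0&1&\chi(\sigma)\\0&0&1\end{pmatrix}\]
is a homomorphism from $G_K$ to the Heisenberg group. On the kernel of $\psi$, the function $\theta$ is the Kummer character of
\[\Theta=\prod_{j=1}^{p-1}b_j^{\,j}\in K(r).\]
So the homomorphism cuts out the field $K(r,\sqrt[p]{1-\alpha},\sqrt[p]{\Theta})$. By Lemma \ref{Lval}, and because $p\mid\sum_jj$, all valuations of $\Theta$ away from $p$ are divisible by $p$. Hence this field is unramified outside $p$, and $\theta$ is a cochain on $G$.

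The restriction $\theta|_D$ is the Kummer character of $\Theta\in K_\pp^\times$. For $j\ne0$,
\[\frac{b_j}{1-\zeta^j}=1+\frac{\zeta^j(1-r)}{1-\zeta^j}\in1+\pp^p .\]
By \eqref{Eca}, the class of $\prod_j(1-\zeta^j)^j$ is $\sum_jj\,c_j+\frac12\sum_jj^2[\zeta]$. This is zero, because $c_{-j}=c_j$ and $p\ge5$. So $\theta|_D$ is unramified, by (L3). Units are norms from unramified extensions, so $\theta|_D\cup\eta|_D=0$ for $\eta\in V_0$. The result follows from \eqref{Elocal}, applied to $-\theta$.
\end{proof}

\section{Polynomials with few terms} \label{Ssparse}

This section is independent of the previous ones. The first lemma is a Wronskian estimate, of the kind used in \cite{BM} and \cite{CGKPS}.

\begin{lemma} \label{Lwronsk}
Let $\cS\subset\{0,\dots,p-2\}$ be a non-empty set with at most $N$ elements, and let $n^*=\max\cS$. Let
\[F=\sum_{n\in\cS}a_n(x^{d_n}-1)(x-1)^n\in\F_p[x,x^{-1}],\]
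where $a_n\neq0$ and $p\nmid d_n$. Suppose that $F\equiv\sum_{l=1}^{N'}x^{m_l}q_l\pmod{(x-1)^p}$, where $m_l\in\Z$ and $q_l\in\F_p[x]$ has degree at most $\delta_l$, with $\delta_l\geq 0$. Set $\delta=\sum_l\delta_l$. Then
\[n^*<N(2N+2N'-3)+\delta .\]
\end{lemma}

\begin{proof}
We work in $R=\F_p[x,x^{-1}]/(x-1)^p$, and ``order'' means order of vanishing at $x=1$. The $n$th summand of $F$ has order exactly $n+1<p$. So $F\neq0$ in $R$, and the dimension $N''$ of the span of the $x^{m_l}q_l$ in $R$ satisfies $1\le N''\le N'$.

Call $x^{m_l}q_l$ a generator of level $0$. For $n\in\cS$, call $x^{d_n}(x-1)^n$ and $(x-1)^n$ generators of level $n$. Let $\cL\subset R$ be the span of all the generators, and let $\cL_t$ be the span of those of level less than $t$. By the hypothesis on $F$, the dimension $M$ of $\cL$ is at most $N''+2N-1$. Going through the generators by increasing level, select a basis $f_1,\dots,f_M$ of $\cL$ among them, with levels $b_1,\dots,b_M$, such that $\{f_l:b_l<t\}$ is a basis of $\cL_t$ for every $t$. Let $o_1<\dots<o_M<p$ be the orders of the non-zero elements of $\cL$.

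Let $W$ be the Wronskian of the Laurent polynomials $f_1,\dots,f_M$. After an invertible linear substitution over $\F_p$, these have orders $o_1,\dots,o_M$. The Vandermonde determinant of the $o_l$ is non-zero modulo $p$. So $W\ne0$, and $W$ has order $\sum o_l-\binom M2$.

On the other hand, if $f=x^m(x-1)^bq$, then the $j$th derivative of $f$ is $x^{m-j}(x-1)^{b-j}$ times a polynomial of degree at most $\deg q+j$. So $W$ is the product of a power of $x$, the factor $(x-1)^{\sum b_l-\binom M2}$, and a polynomial of degree at most $\delta+\binom M2$. Therefore
\begin{equation} \label{Eupper}
\sum_l o_l-\sum_l b_l\le\binom{N''+2N-1}2+\delta .
\end{equation}

Since $f_l\in(x-1)^tR$ when $b_l\ge t$, the left side of \eqref{Eupper} equals
\[\sum_{t\ge1}\bigl(\#\{l:o_l\ge t\}-\#\{l:b_l\ge t\}\bigr)=\sum_{t\ge1}\varepsilon_t,\qquad\text{where }\varepsilon_t=\dim\bigl(\cL_t\cap(x-1)^tR\bigr).\]
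We have $\varepsilon_t\ge N''-t$, because $\dim\cL_t\ge N''$. We also have $\varepsilon_t\ge1$ for $1\le t\le n^*+1$. Indeed, for $t\le n^*$, the sum of the summands of $F$ with $n\ge t$ is non-zero in $R$, has order greater than $t$, and lies in $\cL_t$ by the hypothesis on $F$. For $t=n^*+1$, use the last summand of $F$. Hence
\[\sum_{t\ge1}\varepsilon_t\ge n^*+1+\sum_{t\ge1}\max(N''-t-1,0)=n^*+1+\binom{N''-1}2 .\]
Comparing with \eqref{Eupper} gives $n^*+1\le N(2N+2N''-3)+\delta$.
\end{proof}

We need a version of this estimate for identities between functions on $\F_p^\times$, where exponents are only defined modulo $p-1$.

\begin{lemma} \label{Lsparse}
Let $0\le w\le p-2$. Let $\cS$ be a non-empty set of even integers in $[0,p-3]$ with $w\notin\cS$, and let $n^*=\max\cS$. Let
\[F=\sum_{n\in\cS}a_n(x^{w-n}-1)(x-1)^n,\qquad a_n\in\F_p^\times,\]
and let $h$ be the polynomial of degree at most $p-2$ which agrees with $F$ on $\F_p^\times$.
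\begin{enumerate}
\item Suppose that $n^*>w$, that $\cS$ has at most $N$ elements greater than $w$, and that $h$ has at most $N'$ terms of degree greater than $w$. Then $n^*-w<N(2N+2N'+1)$.
\item Suppose that $\cS$ has at most $N$ elements, that $h$ has at most $N'$ terms, and that $p\ge N(6N+6N'+1)$. Then $n^*<N(2N+2N'-3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $g=\sum_na_n(x-1)^n=\sum_jg_jx^j$. Since each $n$ is even, $F=x^wg(1/x)-g(x)$. Let $w'=p-1-w$. For $0<j<w'$, the coefficient of $x^{w+j}$ in $h$ is $g_{p-1-j}-g_{w+j}$.

Let $g^{(w)}$ be the $w$th derivative of $g$, and write $(n)_w=n(n-1)\cdots(n-w+1)$. Consider
\[\tilde F=(-1)^wx^{w'}g^{(w)}(1/x)-g^{(w)}(x)=\sum_{n\in\cS,\ n>w}a_n(n)_w\,(x^{p-1-n}-1)(x-1)^{n-w}.\]
This is a polynomial of degree at most $w'$, and each coefficient $a_n(n)_w$ is non-zero. Since $(p-1-j)_w\equiv(-1)^w(w+j)_w\pmod p$, the coefficient of $x^j$ in $\tilde F$ is
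\[(w+j)_w\,(g_{p-1-j}-g_{w+j})\qquad(0<j<w').\]
So $\tilde F$ has at most $N'+2$ terms. Apply Lemma \ref{Lwronsk} to $\tilde F$ with $\delta=0$.

(2) Let $C=N(2N+2N'-3)$ and $s=\max(n^*-w,0)$. The exponents occurring in $F$ lie in $[-s,w+s]$. If $w+2s<p-1$, they are distinct modulo $p-1$. Then $F$ has as many terms as $h$, and Lemma \ref{Lwronsk} gives $n^*<C$.

Suppose instead that $w+2s\ge p-1$. Then $s>0$ and $n^*+s\ge p-1$. By (1), $s<C+4N$. Let $F_-$ be the sum of the terms of $F$ with negative exponent. Then
\[F=h+(1-x^{p-1})F_-\equiv h+(1-x^{-1})F_-\pmod{(x-1)^p},\]
and $(1-x^{-1})F_-=x^{-s-1}q$ for a polynomial $q$ of degree at most $s$. Lemma \ref{Lwronsk}, with $N'+1$ summands and $\delta=s$, gives $n^*<C+2N+s$. Therefore
\[p\le n^*+s+1\le C+2N+2s<3C+10N=N(6N+6N'+1),\]
contrary to the hypothesis.
\end{proof}

\section{Cup products of cyclotomic units} \label{Scup}

In Section \ref{Strace}, we prove a trace relation for the classes $c_a\cup c_b$. In Section \ref{Ssupport}, we deduce from (C) that each $\psi_k$ pairs non-trivially with many of the classes $\eta_n\cup\eta_m$. In Section \ref{Srigid}, we use this to solve the equations that arise from Proposition \ref{Pheis}.

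\subsection{A trace relation} \label{Strace}

The next lemma is a form of the Eisenstein property at $p$ of Sharifi's map, proved by Fukaya and Kato \cite{FK}. We give a direct proof by computing on a two-dimensional torus, an idea due to Sharifi and Venkatesh \cite{SV}.

Fix $a,b\in\F_p^\times$. Define $q:\Z^2\to\F_p$ by $q(m,n)=am+bn$, and let $L=\frac1p\ker q\subset\Q^2$. Then $L$ contains $\Z^2$ with index $p$, and $(1,0)$ and $(0,1)$ are primitive vectors of $L$. Since $q(pL)=0$, the map $q$ extends to $L$. Its extensions are $q_t=q_0+t\kappa$ for $t\in\F_p$, where $\kappa:L\to\F_p$ has kernel $\Z^2$.

Subdivide the first quadrant by vectors $u_0=(1,0),u_1,\dots,u_m=(0,1)$ of $L$, in counterclockwise order, so that any two consecutive ones form a basis of $L$. Then $u_{j-1}+u_{j+1}\in\Z u_j$ for $0<j<m$. It follows that
\begin{equation} \label{Ezero}
q_t(u_j)=0\quad\Longrightarrow\quad 0<j<m\ \text{ and }\ q_t(u_{j+1})=-q_t(u_{j-1})\ne0 .
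\end{equation}

\begin{lemma} \label{Ltrace}
With the convention $c_0=0$,
\[c_a\cup c_b=\sum_{t\in\F_p}\ \sum_{j=0}^{m-1}c_{q_t(u_j)}\cup c_{q_t(u_{j+1})}.\]
\end{lemma}

\begin{proof}
Let $\mathbb T=\mathrm{Spec}\,K[L]$, with characters $T^u$ for $u\in L$. Put $T_t^u=\zeta^{q_t(u)}T^u$. For $u\in\Z^2$, this does not depend on $t$. In $K_2$ of the function field of $\mathbb T$, consider
\[\Xi=\sum_{t\in\F_p}\Bigl(\sum_{j=0}^{m-1}\{1-T_t^{u_j},1-T_t^{u_{j+1}}\}-\sum_{j=1}^{m-1}\{-T_t^{u_{j-1}},1-T_t^{u_j}\}\Bigr)-\{1-T_0^{u_0},1-T_0^{u_m}\}.\]

We first check that $\Xi$ has trivial tame symbols on $\mathbb T$. The $u_j$ are primitive and pairwise non-proportional. So the divisors $T_t^{u_j}=1$ are irreducible, and they are distinct for distinct $j$. Fix $t$ and $0<j<m$. On the divisor $T_t^{u_j}=1$, we have $T_t^{u_{j+1}}=y^{-1}$, where $y=T_t^{u_{j-1}}$. The three symbols with the entry $1-T_t^{u_j}$ contribute
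\begin{equation} \label{Ecancel}
(1-y)\,(1-y^{-1})^{-1}(-y)^{-1}=1 .
\end{equation}
For $j=0$, note that $\kappa(u_1)\ne0$ and $pu_1\in u_m+\Z u_0$. So, on the divisor $T_0^{u_0}=1$,
\[\prod_t(1-T_t^{u_1})=1-T_0^{pu_1}=1-T_0^{u_m},\]
and the tame symbol is trivial there as well. The case $j=m$ is symmetric.

The open dual quadrant contains a basis of the dual lattice of $L$. Dualizing gives a basis $u',u''$ of $L$ in which every $u_j$ has positive coordinates. Embed $\mathbb T$ in $\mathbb A^2=\mathrm{Spec}\,K[T^{u'},T^{u''}]$. Each function $1-T_t^{u_j}$ equals $1$ on both axes, and each symbol in $\Xi$ has such an entry. So $\Xi$ has trivial tame symbols on all of $\mathbb A^2$. By \cite[Theorem 2.3]{Milnor}, applied to one variable after the other, $\Xi\in K_2(K)$.

At a $K$-point of $\mathbb A^2$, choose two local parameters, and send a rational function to the leading coefficient of its iterated Laurent expansion. By \cite[Section 2]{Milnor}, this induces a specialization map to $K_2(K)$, which is the identity on $K_2(K)$. Specializing at the origin shows that $\Xi=0$.

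Now specialize at the identity of $\mathbb T$. If $q_t(u_j)\neq0$, then $1-T_t^{u_j}$ specializes to $1-\zeta^{q_t(u_j)}$. If $q_t(u_j)=0$, then the three symbols with the entry $1-T_t^{u_j}$ cancel after specialization, by \eqref{Ezero} and \eqref{Ecancel}. What remains is a relation in $K_2(K)$ among symbols of $p$-units. Passing to cup products and using \eqref{Eca} gives the lemma.
\end{proof}

\subsection{Non-vanishing of many cup products} \label{Ssupport}

For the rest of Section \ref{Scup}, we assume that $p$ is irregular and satisfies (C) and (I).

\begin{notation} \label{Nnum}
Write $i=i_p$, $N=i(i-1)$ and $B=i(6i+1)$. Condition (I) is used only through the inequalities
\begin{equation} \label{Enum}
p\ge i(18i+13),\qquad p\ge N(12N+1),\qquad p\ge2N(4N+1)+2B .
\end{equation}
For $i\ge4$, they follow at once from $p\ge12i^4$. For $i\le3$, they follow from the table below; see the tables in \cite{Wash} for its last column. Note that \eqref{Enum} implies $p>2B$.
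\[\begin{array}{|c|c|c|c|c|}\hline
i&i(18i+13)&N(12N+1)&2N(4N+1)+2B&\text{least $p$ with }i_p=i\\ \hline
1&31&0&14&37\\ \hline
2&98&50&88&157\\ \hline
3&201&438&414&491\\ \hline
\end{array}\]
\end{notation}

Fix $k\in I$ and let $w=p+1-k$, so that $4\le w\le p-3$. For even $n\in[0,p-3]$, define
\[e_k(n)=\tau(\psi_k,\eta_n,\eta_{2-k-n}).\]
The function $e_k$ changes sign under the involution $n\mapsto w-n\bmod(p-1)$. By \eqref{Eeta} and \eqref{Eweights},
\begin{equation} \label{Ephi}
\phi(x,y):=\tau(\psi_k,c_x,c_y)=\sum_ne_k(n)\,x^ny^{w-n}\qquad(x,y\in\F_p^\times).
\end{equation}
By (C) and duality, $\phi$ is not identically zero. Let
\[\cS_k=\{n:\ e_k(n)\ne0,\ n\ne0,\ n\ne w\},\qquad\cS_k^+=\{n\in\cS_k:\ n>w\}.\]
The involution preserves both sets. It acts as $n\mapsto w+p-1-n$ on $\cS_k^+$, and as $n\mapsto w-n$ on the rest of $\cS_k$.

\begin{lemma} \label{Lplus}
The set $\cS_k^+$ is not empty. Hence $\max\cS_k\ge(w+p-1)/2$.
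\end{lemma}

\begin{proof}
Suppose that it is empty. Then $\phi$ agrees on $(\F_p^\times)^2$ with the polynomial
\[P(x,y)=\sum_{0\le n\le w}e_k(n)x^ny^{w-n}.\]
We have $P(x,0)+P(0,-x)=(e_k(w)+e_k(0))x^w=0$. So, by Lemma \ref{Ltrace} and \eqref{Ezero},
\[\phi(a,b)=\sum_{j=0}^{m-1}\ \sum_{t\in\F_p}P\bigl(q_t(u_j),q_t(u_{j+1})\bigr)\]
for all $a,b\in\F_p^\times$. Each inner summand is a polynomial in $t$ of degree at most $w<p-1$, so each inner sum is zero. Thus $\phi=0$, a contradiction. The second statement follows from the involution.
\end{proof}

\begin{proposition} \label{Psupport}
For each $k\in I$, the set $\cS_k$ has more than $\binom i2$ elements $n\ge B$.
\end{proposition}

\begin{proof}
For $x\in\F_p-\{0,1\}$, the Steinberg relation for $(1-\zeta^x)/(1-\zeta)$ reads
\[(c_x-c_1)\cup(c_{x-1}-c_1)=0 .\]
This is the Manin relation of \cite{Busuioc,ShRec}. It gives $\phi(x-1,x)-\phi(x-1,1)=-\phi(x,1)$. Substitute \eqref{Ephi}. The terms with $n\in\{0,w\}$ contribute $e_k(0)(x^w-1)$ to each side, so
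\begin{equation} \label{Emanin}
\sum_{n\in\cS_k}e_k(n)(x^{w-n}-1)(x-1)^n=-\sum_{n\in\cS_k}e_k(n)x^n .
\end{equation}
Both sides vanish at $x=1$, so \eqref{Emanin} holds on $\F_p^\times$.

Let $n^*=\max\cS_k$. By Lemma \ref{Lplus}, $n^*>p/2>B$. Suppose that $\cS_k$ has at most $\binom i2=N/2$ elements $n\ge B$.

First assume that $w\ge2B$. Then every orbit of the involution on $\cS_k$ has an element $n\ge B$, so $|\cS_k|\le N$. By \eqref{Enum}, Lemma \ref{Lsparse}(2) applies to \eqref{Emanin} with $N'=N$. It gives $n^*<N(4N-3)<p/2$, a contradiction.

Now assume that $w<2B$. Every orbit on $\cS_k^+$ has an element greater than $p/2$, so $|\cS_k^+|\le N$. Lemma \ref{Lsparse}(1), with $N'=N$, gives
\[(p-1-w)/2\le n^*-w<N(4N+1).\]
Hence $p<2N(4N+1)+2B$, which contradicts \eqref{Enum}.
\end{proof}

\subsection{Rigidity} \label{Srigid}

\begin{theorem} \label{Trigid}
Suppose that $p$ satisfies {\rm (C)} and {\rm (I)}. Let $\gamma\in V$, and let $x\mapsto A_x$ be a map $\F_p^\times\to U$. Suppose that
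\begin{equation} \label{Esystem}
\tau(A_x-A_y,\ \gamma-A_y+c_{x-y}-c_x-c_y,\ \eta)=0
\end{equation}
for all $x\ne y$ in $\F_p^\times$ and all $\eta\in V_0$. Then $A$ is constant.
\end{theorem}

\begin{proof}
If $p$ is regular, then $U=0$. Otherwise, by Lemma \ref{LU}, we can write
\[A_x=\sum_{k\in I}A^k(x)\psi_k,\qquad A^k(x)=\sum_{d\in\Z/(p-1)}a_{k,d}\,x^d .\]
Suppose that $A$ is not constant, and choose $k_0$ and $d_0\ne0$ with $a_{k_0,d_0}\ne0$.

By Proposition \ref{Psupport}, there is $n_0\in\cS_{k_0}$ with $n_0\ge B$ such that $m=2-k_0-n_0$ satisfies
\[m\not\equiv2-k-k'\pmod{p-1}\qquad\text{for all }k\ne k'\text{ in }I .\]
By \eqref{Eweights} and \eqref{Ediag}, $\tau(U,U,\eta_m)=0$. Also $m\not\equiv0$, because $p+1-k_0\notin\cS_{k_0}$, so $\eta_m\in V_0$. Thus \eqref{Esystem} holds for $\eta=\eta_m$, and for this choice it is linear in $A$.

For $k\in I$, let $n_k\in[0,p-3]$ be congruent to $2-k-m$ modulo $p-1$. The $n_k$ are even and distinct, and $n_{k_0}=n_0$. We have $\tau(\psi_k,c_x,\eta_m)=e_k(n_k)x^{n_k}$ for $x\ne0$. Put $f(x)=\tau(A_x,\gamma,\eta_m)$. Then \eqref{Esystem} becomes
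\[\sum_{k\in I}e_k(n_k)\bigl(A^k(x)-A^k(y)\bigr)\bigl((x-y)^{n_k}-x^{n_k}-y^{n_k}\bigr)=f(y)-f(x).\]
This also holds for $x=y$, so it is an identity of functions on $(\F_p^\times)^2$.

Let $w\in[0,p-2]$ be congruent to $d_0+n_0$ modulo $p-1$. Take the component of this identity which is homogeneous of degree $w$ under scaling by $\F_p^\times$, and set $y=1$. Writing $a_k=e_k(n_k)\,a_{k,w-n_k}$, we find a constant $c$ such that, for all $x\in\F_p^\times$,
\[\sum_ka_k(x^{w-n_k}-1)(x-1)^{n_k}=\sum_ka_k(x^w+x^{w-n_k}-x^{n_k}-1)+c(1-x^w).\]
Discard the indices $k$ with $a_k=0$ or $n_k=w$, which contribute nothing. The index $k_0$ remains. The right side has at most $2i+2$ terms, and $p\ge i(18i+13)$. So Lemma \ref{Lsparse}(2) applies, with $i$ and $2i+2$ in place of $N$ and $N'$. It gives $n_0<i(6i+1)=B$, a contradiction.
\end{proof}

\section{The $K$-rational points of the Fermat curve} \label{Spoints}

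\subsection{The second case}

The descent below is Kummer's, written in a single variable. Theorem \ref{Trigid} replaces both of his uses of regularity: the triviality of the $p$-part of the class group, and his lemma on units.

\begin{theorem} \label{Tsecond}
Suppose that $p$ satisfies {\rm (C)} and {\rm (I)}, and let $\varepsilon\in\Z[\zeta]^\times$. Then $x^p+y^p=\varepsilon z^p$ has no solution in $K^\times$ with $v(x)=v(y)=0<v(z)$.
\end{theorem}

\begin{proof}
For $n\ge1$, let
\[\cD_n=\{\alpha\in K^{\times p}\ :\ v(1-\alpha)=np\ \text{ and }\ [1-\alpha]\in V\}.\]
A solution gives the element $\alpha=(-x/y)^p$ of $\cD_{v(z)}$, since $1-\alpha=\varepsilon(z/y)^p$. So it suffices to show that every $\cD_n$ is empty. By (L2), $\cD_1$ is empty.

Let $n\ge2$ and $\alpha\in\cD_n$. By (L2), we can write $\alpha=r^p$ with $r\in K$ and $v(r-1)\ge2$. By (L1), $v(r-1)=(n-1)p+1$. For $a,b\in\F_p^\times$, define
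\[\beta_a=\frac{r-\zeta^a}{1-\zeta^a}=1+\frac{r-1}{1-\zeta^a},\qquad\alpha_{a,b}=\frac{\beta_a}{\beta_b}.\]
For $a\ne b$, we have
\begin{equation} \label{Edescent}
1-\alpha_{a,b}=\frac{r-1}{\beta_b}\cdot\frac{\zeta^b-\zeta^a}{(1-\zeta^a)(1-\zeta^b)},\qquad\text{so}\qquad v(1-\alpha_{a,b})=(n-1)p .
\end{equation}
Let $A_a=[\beta_a/\beta_1]$ and $\gamma=[(r-1)/\beta_1]$. These classes are in $V$, by Lemma \ref{Lval}. By \eqref{Eca} and \eqref{Edescent},
\begin{equation} \label{Eclasses}
[\alpha_{a,b}]=A_a-A_b,\qquad[1-\alpha_{a,b}]=\gamma-A_b+c_{a-b}-c_a-c_b .
\end{equation}
In particular, both classes in \eqref{Eclasses} are in $V$.

Suppose that $n=2$. By (L3), the abelian extension $K(\sqrt[p]{\alpha_{1,2}})/K$ is unramified everywhere. The principal prime $\pp$ splits in it, so $\alpha_{1,2}\in K_\pp^{\times p}$. Since $v(1-\alpha_{1,2})=p$, this contradicts (L2). So $\cD_2$ is empty.

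Suppose that $n\ge3$. Then $v(1-\alpha_{a,b})\ge2p$ for all $a\ne b$. By Proposition \ref{Pheis} and \eqref{Eclasses}, the classes $A_a$ lie in $U$ and satisfy \eqref{Esystem}. By Theorem \ref{Trigid}, they are all equal. So $\alpha_{1,2}\in K^{\times p}$, and hence $\alpha_{1,2}\in\cD_{n-1}$. By induction, $\cD_n$ is empty.
\end{proof}

\subsection{The first case}

Criteria for the first case over $K$ are due to Kolyvagin \cite{Kol2}. For completeness, we prove the one that we need. The argument derives Kummer's congruences and then follows Eichler \cite{Eichler}. It does not use (C).

\begin{proposition} \label{Pfirst}
If $(i_p+1)(i_p+2)<p-2$, then $x^p+y^p+z^p=0$ has no solution in $K^\times$ with $v(x)=v(y)=v(z)=0$.
\end{proposition}

\begin{proof}
Identify $\Z[\zeta]/p$ with $\F_p[T]/(T^{p-1})$ by sending $\zeta$ to the truncated series $e^T$. Then $\sigma_a(T)=aT$. The truncated logarithm, extended by zero on $\F_p^\times$, is a homomorphism on the units of this ring. Each class in $V_0$ is represented by an element of valuation $0$ at $\pp$. So we obtain a $\Delta$-equivariant linear map
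\[\ell:V_0\to T\,\F_p[T]/(T^{p-1}).\]
Its image is $\Delta$-stable, so it is spanned by monomials $T^n$. If $n\ge3$ is odd and $T^n$ is in the image, then $V^{(n)}\ne0$. The $p$-units contribute nothing to this eigenspace, so $\Cl(K)[p]^{(n)}\ne0$. Then $p\mid B_{p-n}$ by Herbrand's theorem \cite[Theorem 6.17]{Wash}. Thus at most $i_p$ odd exponents $n\ge3$ occur.

Suppose that there is a solution. Then $x+y+z\equiv0\pmod\pp$. Since $p>3$, the three residues are not all equal, and we may assume that $x\not\equiv y$. So $r=-x/y$ has residue $t\in\F_p-\{0,\pm1\}$. Write
\[\log\frac{r-e^Z}{r-1}\equiv\sum_{n=1}^{p-2}L_n(r)Z^n\pmod{Z^{p-1}},\]
where $L_n(r)$ is a polynomial in $1/(r-1)$ with $p$-integral coefficients. By Lemma \ref{Lval}, the class of $(r-\zeta^j)/(r-1)$ is in $V_0$. Its image under $\ell$ is $\sum_nj^nL_n(r)T^n$. Letting $j$ vary, we see that each $L_n(r)T^n$ is in the image of $\ell$. The coefficient of $T^n$ in this element is $L_n(t)$. So $L_n(t)\ne0$ for at most $i_p$ odd values $n\in[3,p-2]$.

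Let $H(Y)=\frac Y{Y-t}+\frac1{1-tY}$. The logarithmic derivative of $(t-e^Z)/(t-e^{-Z})$ is
\[H(e^Z)\equiv2\sum_{n\text{ odd}}nL_n(t)Z^{n-1}\pmod{Z^{p-2}},\]
which has at most $i_p$ non-constant terms. So there are $b_1,\dots,b_{i_p+1}\in\F_p$, not all zero, such that $R(Y)=\sum_ab_aH(Y^a)$ satisfies $R(Y)\equiv R(1)\pmod{(Y-1)^{p-2}}$. The rational function $R$ has degree at most $(i_p+1)(i_p+2)<p-2$, so it is constant. But if $a$ is minimal with $b_a\ne0$, then the coefficient of $Y^a$ in the expansion of $R$ at $Y=0$ is $b_a(t-t^{-1})\ne0$. This is a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem} \label{Tmain}
If the prime $p\ge5$ satisfies {\rm (C)} and {\rm (I)}, then $X(K)$ consists of the $3p$ cusps.
\end{theorem}

\begin{proof}
A point which is not a cusp gives a solution of $x^p+y^p+z^p=0$ in $K^\times$. After scaling and permuting, we may assume that $v(x)=v(y)=0\le v(z)$. Theorem \ref{Tsecond} excludes $v(z)>0$. Proposition \ref{Pfirst} excludes $v(z)=0$; its hypothesis follows from $p\ge5$ if $i_p=0$, and from \eqref{Enum} otherwise.
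\end{proof}

\section{The Fermat curve when $p<2^{31}$} \label{Srange}

Let $\lambda_p$ be the Iwasawa $\lambda$-invariant of the cyclotomic $\Z_p$-extension of $K$. We use the following result, in the case of tame level $1$. See also \cite[Section 2.6]{FKS}.

\begin{theorem}[{Fukaya--Kato \cite[Theorem 7.2.8]{FK}}] \label{TFK}
Let $p\ge5$. Suppose that none of the Kubota--Leopoldt $p$-adic $L$-functions of the even characters of $\Delta$, viewed as Iwasawa power series, has a multiple zero. Then $\HH^2(G,\Z_p(2))^+$ is generated by the cup products $(1-\zeta^a)\cup(1-\zeta^b)$.
\end{theorem}

\begin{corollary} \label{Clambda}
Suppose that $p\ge5$ satisfies Vandiver's conjecture and {\rm (I)}, and that $\lambda_p=i_p$. Then $X(K)$ consists of the $3p$ cusps.
\end{corollary}

\begin{proof}
Exactly $i_p$ of the power series in Theorem \ref{TFK} have a zero. The total number of their zeros, with multiplicity, is $\lambda_p^-\le\lambda_p=i_p$. So all the zeros are simple, and Theorem \ref{TFK} applies. Since $G$ has $p$-cohomological dimension at most $2$, the group $\HH^2(G,\Z_p(2))$ surjects onto $\HH^2(G,\mu_p^{\otimes2})$. By Vandiver's conjecture and \eqref{EH2}, the latter group equals its plus part. Thus (C) holds, and Theorem \ref{Tmain} applies.
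\end{proof}

\begin{corollary} \label{Crange}
For every prime $5\le p<2^{31}$, the equation $x^p+y^p=z^p$ has no solution in $\Q(\zeta_p)$ with $xyz\ne0$.
\end{corollary}

\begin{proof}
By \cite[Section 1]{HHO}, every such $p$ satisfies Vandiver's conjecture, $\lambda_p=i_p$, and $i_p\le9$. It remains to check (I). If $p>125000$, then $12i_p^4\le78732<p$. If $p<125000$, then $i_p\le5$, and $i_p\le3$ when $p<12613$ \cite{Wagstaff}. Since $12\cdot5^4=7500<12613$, condition (I) holds for these primes as well.
\end{proof}

\end{document}
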